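\documentclass[10pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The critical dimension for the fourth order MEMS problem\\ on an arbitrary domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $\Delta^2u=\frac{\lambda}{(1-u)^2}$ on an arbitrary smooth bounded domain $\Omega\subset\R^N$, with either Dirichlet or Navier boundary conditions. We prove that for $N\le 8$ all semi-stable solutions stay uniformly below $1$, so that the extremal solution $u^*$ is regular. This range is optimal. It was known for the ball, while on general domains regularity was known under Navier conditions for $N\le7$. We also prove that the touchdown set $\{u^*=1\}$ is finite when $N=9$ and has Hausdorff dimension at most one when $N=10$. The results extend to the nonlinearity $(1-u)^{-p}$, $p>1$, and for $p\ge3$ the bound on the touchdown set holds in every dimension.
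\end{abstract}

\section{Introduction}

A thin plate, pulled by an electrostatic force towards an electrode at height $1$, is the basic component of many Micro-Electromechanical Systems (MEMS). When stretching is neglected, its deflection $u$ solves
\[
\Delta^2u=\frac{\lambda}{(1-u)^p},\qquad u<1\qquad\text{in }\Omega, \tag*{$(P)_\lambda$}
\]
with $p=2$ and with $\lambda>0$ measuring the applied voltage (see \cite{BP,LY}). Here $\Omega$ is a smooth bounded domain of $\R^N$, and we allow any $p>1$. The plate is either clamped or pinned, that is, we impose one of the conditions
\[
{\rm (D)}\quad u=\partial_\nu u=0\ \text{ on }\partial\Omega,\qquad\qquad {\rm (N)}\quad u=\Delta u=0\ \text{ on }\partial\Omega .
\]
A branch of semi-stable solutions $u_\lambda$ issues from $u=0$ and ends at a pull-in voltage $\lambda^*$. Its limit $u^*$ is the extremal solution, and the question is whether $u^*$ is regular ($\max u^*<1$) or touches the electrode. For the second order model $-\Delta u=\lambda(1-u)^{-2}$, the extremal solution is regular on every domain if $N\le7$, and singular on the ball if $N\geq 8$ \cite{GG}.

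\medskip\noindent For $(P)_\lambda$ with $p=2$, the answer is known when $\Omega$ is a ball. Under (D), Cowan, Esposito and Ghoussoub \cite{CEG} proved that $u^*$ is regular for $N\le8$ and singular for $N\ge17$. Together with Moradifam \cite{CEGM}, they then showed that it is singular for all $N\ge9$. The same dichotomy holds under (N) \cite{Mo}. These proofs follow the method of D\'avila, Dupaigne, Guerra and Montenegro \cite{DDGM}, and they depend on radial symmetry and on a maximum principle.

\medskip\noindent On other domains the theory has remained incomplete. Under (N) the maximum principle is still available, and regularity was obtained for $N\le4$ in \cite{GW1}, for $N=5$ in \cite{CEG2}, for $N=6$ in \cite{CG} and for $N=7$ in \cite{GW2}. Cowan and Ghoussoub \cite{CG} expected the correct range to be $N\le8$. Under (D) the maximum principle fails in general. Solutions exist for small $\lambda$ \cite{LY} (see also the discussion in \cite{LW}), but we know of no corresponding regularity theory on an arbitrary domain.

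\medskip\noindent Our main result gives the optimal range for both problems, and describes the singularities in the next two dimensions.

\begin{thm}\label{main}
Let $p=2$, let $\Omega\subset\R^N$ be any smooth bounded domain, and impose either {\rm (D)} or {\rm (N)}.
\begin{enumerate}
\item If $1\le N\le8$, there is $\delta=\delta(\Omega)>0$ such that every semi-stable classical solution of $(P)_\lambda$, for any $\lambda>0$, satisfies $u\le1-\delta$. In particular, $u^*$ is a classical solution.
\item If $N=9$, the set $\{u^*=1\}$ is finite. If $N=10$, its Hausdorff dimension is at most $1$.
\end{enumerate}
\end{thm}

\noindent The ball in $\R^9$, where $u^*$ equals $1$ exactly at the origin \cite{CEGM}, shows that (1) is optimal and that the finite set in (2) need not be empty.

\medskip\noindent As in \cite{DDGM,CEG}, we test stability near a touchdown point on the Hardy--Rellich profile $|x|^{(4-N)/2}$. In those papers the constant is identified through a sharp pointwise comparison with the explicit singular solution. We show that a growth bound with an \emph{arbitrary} constant is enough, because the sharp constant is recovered by averaging the equation over many scales. The passage from stability to H\"older bounds, and the use of blow-up and dimension reduction, have second order precedents in \cite{Me,DWW}. For part (2) we start from the identity behind the monotonicity formula of D\'avila, Dupaigne, Wang and Wei \cite{DDWW}. In our setting its dissipation term has no sign, and we compensate for this by using stability a second time, in a way reminiscent of the circle and Popov criteria of control theory.

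\medskip\noindent We now fix the terminology. Let $X=H^2_0(\Omega)$ in case (D) and $X=H^2(\Omega)\cap H^1_0(\Omega)$ in case (N). A classical solution is a solution $u\in C^4(\overline\Omega)$ with $\max u<1$. No lower bound on $u$ is assumed.

\begin{dfn}
A function $u\in X\cap C(\overline\Omega)$ is an energy solution of $(P)_\lambda$ if $u\le1$, $(1-u)^{-p-1}\in L^1(\Omega)$ and
\[
\int_\Omega\Delta u\,\Delta\phi=\lambda\int_\Omega\frac{\phi}{(1-u)^p}\qquad\forall\,\phi\in X\cap L^\infty(\Omega).
\]
It is semi-stable if
\[
\mu_1(u):=\inf\Big\{\int_\Omega(\Delta\phi)^2-p\lambda\int_\Omega\frac{\phi^2}{(1-u)^{p+1}}:\ \phi\in X,\ \|\phi\|_{L^2}=1\Big\}\ge0 .
\]
\end{dfn}

\noindent Since minimal solutions are not available under (D), we put
\[
\lambda^*:=\sup\big\{\Lambda>0:\ (P)_\lambda\text{ has a semi-stable classical solution for every }\lambda\in(0,\Lambda)\big\}.
\]
Proposition \ref{branch} shows that $0<\lambda^*<\infty$, that the semi-stable solution $u_\lambda$ is unique, and that $u^*:=\lim_{\lambda\nearrow\lambda^*}u_\lambda$ exists. In case (N), and in case (D) on a ball with $p=2$, a semi-stable minimal solution exists at every $\lambda$ below the supremum of the parameters that admit a classical solution (see \cite{CDG,CG}). In these cases $\lambda^*$ and $u^*$ are therefore the usual pull-in voltage and extremal solution.

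\medskip\noindent To state the result for general $p$, set
\[
a:=\frac4{p+1}\in(0,2),\qquad K_n:=a(2-a)(n+a-2)(n+a-4),\qquad H_n:=\frac{n^2(n-4)^2}{16},
\]
\[
N_p:=\min\{n\in\mathbb N:\ n\ge5,\ pK_n\le H_n\}.
\]
For $p=2$ and $n=5,\dots,9$, the approximate values of $pK_n$ are $18.0$, $31.6$, $48.8$, $69.5$, $93.8$, and those of $H_n$ are $1.6$, $9$, $27.6$, $64$, $126.6$. Hence $N_2=9$. Similarly $N_3=10$ and $N_4=11$.

\begin{thm}\label{general}
Let $p>1$, let $\Omega\subset\R^N$ be a smooth bounded domain, and impose either {\rm (D)} or {\rm (N)}.
\begin{enumerate}
\item If $N<N_p$, there is $\delta=\delta(\Omega,p)>0$ such that every semi-stable classical solution of $(P)_\lambda$, $\lambda>0$, satisfies $u\le1-\delta$. Moreover, $u^*$ is classical and $\mu_1(u^*)=0$.
\item Assume that $N\ge N_p$ and
\begin{equation}\label{cond}
(a-1)(N+a-3)<3 .
\end{equation}
Then $\{u^*=1\}$ has Hausdorff dimension at most $N-N_p$, and it is finite if $N=N_p$.
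\end{enumerate}
\end{thm}

\noindent Condition \eqref{cond} holds for all $N$ if $p\ge3$, and for $N\le10$ if $p=2$. Thus Theorem \ref{main} is a special case of Theorem \ref{general}.

\section{A priori estimates on a general domain}

Throughout, $\gamma:=a/4$, so that $0<\gamma<\min\{1,a\}$. We shall use the following consequence of a dyadic decomposition. If $N\ge5$, $F\ge0$ and $\int_{B_r(x)}F\le Ar^{N-4+a}$ for all $r>0$, then for $0\le\beta<a$ and $\rho>0$,
\begin{equation}\label{pot}
\int_{B_\rho(x)}|x-z|^{4-N-\beta}F(z)\,dz\le CA\rho^{a-\beta},\qquad
\int_{\R^N\setminus B_\rho(x)}|x-z|^{2-N}F(z)\,dz\le CA\rho^{a-2}.
\end{equation}

\subsection{Interior estimates}

\begin{dfn}
For $U\subset\R^N$ open, $\cS(U)$ is the set of $0\le v\in L^1_{loc}(U)$ such that $v^{-p-1}\in L^1_{loc}(U)$, $\Delta^2v=-v^{-p}$ in the sense of distributions, and
\begin{equation}\label{stab}
p\int_U v^{-p-1}\phi^2\le\int_U(\Delta\phi)^2\qquad\forall\,\phi\in C_c^\infty(U).
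\end{equation}
\end{dfn}

\noindent If $u$ is a semi-stable energy solution of $(P)_\lambda$, then $\lambda^{-1/(p+1)}(1-u)\in\cS(\Omega)$. The class is preserved by the rescalings $v\mapsto r^{-a}v(x_0+r\,\cdot)$. Taking a cut-off function in \eqref{stab} and then using H\"older's inequality, we get
\begin{equation}\label{morrey}
\int_{B_r(x)}v^{-p-1}\le Cr^{N-4},\qquad\int_{B_r(x)}v^{-p}\le Cr^{N-4+a}\qquad\text{whenever }B_{2r}(x)\subset U,
\end{equation}
with $C=C(N,p)$.

\begin{lemma}\label{growth}
Let $v\in\cS(B_8)$ and $M:=1+\int_{B_4}v$. Then $v$ has a continuous representative, and for $x,y\in B_1$,
\[
|v(x)-v(y)|\le CM|x-y|^\gamma,\qquad v(y)\le2v(x)+C|x-y|^a+CM|x-y|^2,
\]
where $C=C(N,p)$.
\end{lemma}

\begin{proof}
We only use the equation, the sign of $v$ and \eqref{morrey}. All three persist when dummy variables are added, so we may assume $N\ge5$.

Let $F=v^{-p}\mathbf 1_{B_4}$. By \eqref{morrey}, $\int_{B_r(x)}F\le Cr^{N-4+a}$ for all $x\in\R^N$ and $r>0$. Let $w=\Gamma*F$, where $\Gamma=c_N|x|^{4-N}$ is the fundamental solution of $\Delta^2$. By \eqref{pot}, $0\le w\le C$ in $B_4$. Since
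\[
|\Gamma(x-z)-\Gamma(y-z)|\le C|x-y|^\gamma\big(|x-z|^{4-N-\gamma}+|y-z|^{4-N-\gamma}\big),
\]
\eqref{pot} also gives $\|w\|_{C^{0,\gamma}(B_4)}\le C$. The function $v+w$ is biharmonic in $B_4$, so $\|v+w\|_{C^2(B_3)}\le CM$. This proves the first estimate, and continuity everywhere follows by rescaling.

Next put $h=y-x$, so that $x\pm h\in B_3$. The quantity $|\Gamma(x+h-z)+\Gamma(x-h-z)-2\Gamma(x-z)|$ is at most $C|h|^2|x-z|^{2-N}$ when $|x-z|\ge2|h|$. On $B_{2|h|}(x)$ we estimate its three terms separately. By \eqref{pot}, $|w(x+h)+w(x-h)-2w(x)|\le C|h|^a$. Therefore
\[
v(x+h)+v(x-h)-2v(x)\le C|h|^a+CM|h|^2,
\]
and it remains to drop $v(x-h)\ge0$.
\end{proof}

\noindent Since $a<2$, the lemma shows that for $v\in\cS(U)$,
\begin{equation}\label{zero}
v(x_0)=0\quad\Longrightarrow\quad v(x)\le A|x-x_0|^a\ \text{ near }x_0,\ \text{ for some }A>0 .
\end{equation}
Where $v>0$, it is smooth by elliptic regularity.

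\begin{lemma}\label{compact}
Let $v_k\in\cS(U_k)$, where every compact subset of $U$ lies in $U_k$ for large $k$. If $(v_k)$ is locally uniformly bounded in $U$, then a subsequence converges locally uniformly to some $v\in\cS(U)$.
\end{lemma}

\begin{proof}
A locally uniformly convergent subsequence exists by Lemma \ref{growth}. By \eqref{morrey} and Fatou's lemma, $v^{-p-1}\in L^1_{loc}$ and \eqref{stab} holds for $v$. In particular $v>0$ a.e. The functions $v_k^{-p}$ converge a.e.\ to $v^{-p}$ and are bounded in $L^{(p+1)/p}_{loc}$. Hence they converge in $L^1_{loc}$, and the equation passes to the limit.
\end{proof}

\subsection{Estimates up to the boundary}

In this subsection $C$ depends only on $\Omega$ and $p$, and $d(x)={\rm dist}(x,\partial\Omega)$. In the next proof, the use of the squared torsion function for the clamped plate is borrowed from Schnieders and Sweers \cite{SS}.

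\begin{lemma}\label{finite}
If $(P)_\lambda$ has a classical solution, then $\lambda\le C$.
\end{lemma}

\begin{proof}
There is $\phi\in C^\infty(\overline\Omega)$ which satisfies the boundary conditions, with $\phi>0$ and $\Delta^2\phi\ge1$ in $\Omega$. In case (N), solve $\Delta^2\phi=1$. In case (D), take $\phi=e^2$, where $-\Delta e=1$ in $\Omega$ and $e=0$ on $\partial\Omega$; then $\Delta^2\phi=4|D^2e|^2+2$. Testing $(P)_\lambda$ on $\phi$ and writing $v=1-u>0$, we find
\[
\int_\Omega\Delta^2\phi=\int_\Omega\big(\lambda\phi v^{-p}+v\Delta^2\phi\big)\ge\int_\Omega\big(\lambda\phi v^{-p}+v\big)\ge\int_\Omega(\lambda\phi)^{\frac1{p+1}} . \qedhere
\]
\end{proof}

\noindent For $N\ge5$, the Green function $G$ of $\Delta^2$ satisfies, under either boundary condition,
\begin{equation}\label{green}
G(x,y)\ge-C,\qquad|G(x,y)|\le C\,d(x)^\gamma|x-y|^{4-N-\gamma}.
\end{equation}
In case (D) we use the estimate of Grunau, Robert and Sweers \cite{GRS}, valid on every smooth bounded domain:
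\[
-C\,d(x)^2d(y)^2\le G(x,y)\le C|x-y|^{4-N}\min\Big\{1,\frac{d(x)^2d(y)^2}{|x-y|^4}\Big\}.
\]
It implies \eqref{green}, because $d(y)\le2|x-y|$ whenever $d(x)\le|x-y|$. In case (N), $G(x,y)=\int_\Omega G_1(x,z)G_1(z,y)\,dz$, where the Green function of the Laplacian satisfies $0<G_1(x,z)\le C|x-z|^{2-N}\min\{1,d(x)/|x-z|\}$ (see \cite{GrW}). Hence
\[
0<G(x,y)\le C\,d(x)^\gamma\int_{\R^N}|x-z|^{2-N-\gamma}|z-y|^{2-N}dz=C'd(x)^\gamma|x-y|^{4-N-\gamma}.
\]

\begin{lemma}\label{boundary}
Every semi-stable classical solution of $(P)_\lambda$ satisfies
\begin{equation}\label{energy}
\int_\Omega(\Delta u)^2+\int_\Omega\frac1{(1-u)^{p+1}}\le C
\end{equation}
and
\begin{equation}\label{decay}
|u(x)|\le C\lambda^{\frac1{p+1}}d(x)^\gamma\qquad\text{in }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Write $v=1-u$, and recall that $\lambda\le C$. For $s<1$ let
\[
g(s):=\frac{ps^2}{(1-s)^{p+1}}-\frac s{(1-s)^p}=\frac{s((p+1)s-1)}{(1-s)^{p+1}} .
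\]
Considering separately $s\ge\frac34$ and $s<\frac34$, we see that $(1-s)^{-p-1}\le3g(s)+C$. Given $\zeta\in C^\infty(\overline\Omega)$, we test stability on $u\zeta\in X$ and the equation on $u\zeta^2\in X$. This gives
\begin{equation}\label{cacc}
J:=\lambda\int_\Omega\zeta^2v^{-p-1}\le3E+C\lambda\int_\Omega\zeta^2,\qquad E:=\int_\Omega(\Delta(u\zeta))^2-\int_\Omega\Delta u\,\Delta(u\zeta^2).
\end{equation}
For $\zeta\equiv1$ we have $E=0$, so $\int_\Omega v^{-p-1}\le C$. Since $uv\le1$, also $\int_\Omega(\Delta u)^2=\lambda\int_\Omega uv^{-p}\le\lambda\int_\Omega v^{-p-1}$. This proves \eqref{energy}.

If $N\le4$, the $L^q$ estimates of \cite{ADN} and \eqref{energy} give $\|u\|_{W^{4,(p+1)/p}}\le C\lambda$. As $4-\frac{Np}{p+1}\ge a>\gamma$, this space embeds in $C^{0,\gamma}(\overline\Omega)$, and \eqref{decay} follows.

Let now $N\ge5$. From $u(x)=\lambda\int_\Omega G(x,y)v(y)^{-p}dy$, the first part of \eqref{green} and \eqref{energy}, we obtain $-C\le u<1$. Fix $x\in\Omega$ and $0<r\le{\rm diam}\,\Omega$. Take $\zeta=\eta^2$, where $\eta$ is a standard cut-off equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$. Then $|\nabla\zeta|^2\le C\zeta/r^2$ and $|\Delta\zeta|\le C/r^2$. Put $I=\int_\Omega\zeta^2(\Delta u)^2$ and $R=2\nabla u\cdot\nabla\zeta+u\Delta\zeta$. Expanding, we have
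\[
E=\int_\Omega\big(R^2-2u\Delta u\,|\nabla\zeta|^2\big).
\]
Since $u$ is uniformly bounded and vanishes on $\partial\Omega$,
\[
\int_\Omega\zeta|\nabla u|^2=-\int_\Omega\zeta u\Delta u+\frac12\int_\Omega u^2\Delta\zeta\le C\big(r^{N/2}I^{1/2}+r^{N-2}\big).
\]
It follows that $|E|+\int_\Omega R^2\le C(r^{N-4}+r^{N/2-2}I^{1/2})$. On the other hand, $\zeta\Delta u=\Delta(u\zeta)-R$, so
\[
I\le2\lambda\int_\Omega u\zeta^2v^{-p}+2E+2\int_\Omega R^2\le2J+2E+2\int_\Omega R^2 .
\]
Combining this with \eqref{cacc}, we get $I+J\le C(r^{N-4}+r^{N/2-2}I^{1/2})$, and therefore $J\le Cr^{N-4}$. By H\"older's inequality,
\[
\int_{\Omega\cap B_r(x)}\lambda v^{-p}\le C\lambda^{\frac1{p+1}}r^{N-4+a},
\]
and this bound extends trivially to all $r>0$. Now \eqref{decay} follows from the second part of \eqref{green} and from \eqref{pot} with $\beta=\gamma$.
\end{proof}

\subsection{The branch of semi-stable solutions}

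\begin{prop}\label{branch}
The following hold in every dimension.
\begin{enumerate}
\item For each $\lambda>0$, $(P)_\lambda$ has at most one semi-stable energy solution.
\item One has $0<\lambda^*<\infty$. As $\lambda\nearrow\lambda^*$, $u_\lambda$ converges uniformly on $\overline\Omega$ and weakly in $X$ to a semi-stable energy solution $u^*$ of $(P)_{\lambda^*}$.
\item If $\max u^*<1$, then $u^*$ is classical and $\mu_1(u^*)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $f(s)=(1-s)^{-p}$. As $f'$ is strictly convex,
\[
(f(s)-f(t))(s-t)<\tfrac12(f'(s)+f'(t))(s-t)^2\qquad\text{for }s\ne t,\ s,t<1 .
\]
If $u_1\ne u_2$ were two semi-stable energy solutions, then $z=u_1-u_2\in X\cap L^\infty$ would satisfy
\[
\int_\Omega(\Delta z)^2=\lambda\int_\Omega(f(u_1)-f(u_2))z<\frac\lambda2\int_\Omega(f'(u_1)+f'(u_2))z^2\le\int_\Omega(\Delta z)^2,
\]
which is absurd.

\medskip\noindent (2) The Implicit Function Theorem at $(\lambda,u)=(0,0)$ gives $\lambda^*>0$, and Lemma \ref{finite} gives $\lambda^*<\infty$. Let $\lambda_k\nearrow\lambda^*$. By Lemmas \ref{compact} and \ref{boundary}, a subsequence of $u_{\lambda_k}$ converges weakly in $X$ and locally uniformly in $\Omega$. By \eqref{decay}, the convergence is uniform on $\overline\Omega$. Using \eqref{energy} and arguing as in Lemma \ref{compact}, we see that the limit is a semi-stable energy solution of $(P)_{\lambda^*}$. By (1), it does not depend on the sequence.

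\medskip\noindent (3) Elliptic regularity shows that $u^*$ is classical. If $\mu_1(u^*)>0$, the Implicit Function Theorem would give classical solutions with $\mu_1>0$ for all $\lambda$ near $\lambda^*$, contrary to the definition of $\lambda^*$.
\end{proof}

\section{Regularity of the extremal solution for $1\le N<N_p$}

The heart of the matter is the following local statement.

\begin{thm}\label{local}
If $N<N_p$, then every $v\in\cS(U)$ is positive, and hence smooth, in $U$.
\end{thm}

\begin{proof}
Suppose that $v$ vanishes somewhere. After translating and rescaling, \eqref{zero} allows us to assume that $\overline{B}_1\subset U$ and
\[
V(x):=|x|^{-a}v(x)\le A\qquad\text{in }B_1\setminus\{0\}.
\]
Then $v^{-p-1}\ge A^{-p-1}|x|^{-4}$, which contradicts $v^{-p-1}\in L^1_{loc}$ if $N\le4$. So let $5\le N<N_p$, and write $K=K_N>0$.

For $T>2$, choose a smooth function $\chi=\chi(\log|x|)$ with values in $[0,1]$, equal to $1$ for $-T\le\log|x|\le-1$ and supported in $-T-1<\log|x|<0$. We require its derivatives of order at most four in the variable $\log|x|$ to be bounded independently of $T$. They vanish outside two annuli, whose union $\cA$ satisfies $\int_\cA|x|^{-N}dx\le C$. The measure
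\[
d\varrho:=\chi^2|x|^{-N}dx
\]
has total mass $M_T\to\infty$ as $T\to\infty$. Below, $O(1)$ denotes quantities bounded independently of $T$.

We first test \eqref{stab} on $\phi=|x|^{(4-N)/2}\chi$. Since $\Delta\phi=|x|^{-N/2}\big(-\frac{N(N-4)}4\chi+O(1)\mathbf 1_\cA\big)$ and $a(p+1)=4$, we get
\begin{equation}\label{one}
p\int V^{-p-1}d\varrho\le H_NM_T+O(1).
\end{equation}
Next we test the equation on $\psi=|x|^{4-N-a}\chi^2$. Recall that
\[
\Delta^2|x|^\alpha=\alpha(\alpha-2)(\alpha+N-2)(\alpha+N-4)|x|^{\alpha-4},
\]
and note that the coefficient equals $-K$ for $\alpha=4-N-a$. Thus $\Delta^2\psi=|x|^{-N-a}(-K\chi^2+O(1)\mathbf 1_\cA)$. Since $V\le A$, the identity $\int v\Delta^2\psi=-\int v^{-p}\psi$ becomes
\begin{equation}\label{two}
\int(V^{-p}-KV)\,d\varrho=O(1).
\end{equation}
Finally, for every $V>0$ the numbers $V^{-p-1}-K$ and $1-K^{1/(p+1)}V$ have the same sign. The nonnegativity of their product reads
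\[
V^{-p-1}\ge K+K^{\frac1{p+1}}(V^{-p}-KV).
\]
Integrating with respect to $\varrho$ and using \eqref{one} and \eqref{two}, we arrive at $pKM_T\le H_NM_T+O(1)$. Letting $T\to\infty$ gives $pK_N\le H_N$, which contradicts $N<N_p$.
\end{proof}

\noindent Theorem \ref{local} is sharp for every $p>1$. Indeed, if $n=N_p$, then $K_n^{-1/(p+1)}|x|^a$ belongs to $\cS(\R^n)$, by the Hardy--Rellich inequality $\int(\Delta\phi)^2\ge H_n\int|x|^{-4}\phi^2$.

\begin{proof}[Proof of Theorem \ref{general}(1)]
Suppose that $u_k$ are semi-stable classical solutions of $(P)_{\lambda_k}$ with $u_k(x_k)\to1$. By Lemma \ref{finite} and \eqref{decay}, both $\lambda_k$ and $d(x_k)$ are bounded away from zero, and the functions $v_k=\lambda_k^{-1/(p+1)}(1-u_k)\in\cS(\Omega)$ are uniformly bounded. Along a subsequence, $x_k\to x_0\in\Omega$ and, by Lemma \ref{compact}, $v_k\to v\in\cS(\Omega)$ locally uniformly. Then $v(x_0)=0$, contradicting Theorem \ref{local}. This proves the existence of $\delta$. The statements on $u^*$ follow from Proposition \ref{branch}.
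\end{proof}

\noindent We also obtain a Liouville theorem, whose range of dimensions cannot be enlarged in view of the example above.

\begin{cor}
If $N<N_p$, there is no $v\in\cS(\R^N)$ with $\liminf_{R\to\infty}R^{-N-2}\int_{B_R}v=0$.
\end{cor}

\begin{proof}
Lemma \ref{growth}, applied to $v_R=R^{-a}v(R\,\cdot)$, gives for $|y|<R$
\[
v(y)\le2v(0)+C|y|^a+C\Big(R^{a-2}+R^{-N-2}\int_{B_{4R}}v\Big)|y|^2 .
\]
Hence $v(y)\le2v(0)+C|y|^a$ in $\R^N$. By Lemma \ref{compact}, along a sequence $R\to\infty$ the functions $v_R$ converge to an element of $\cS(\R^N)$ that vanishes at $0$. This contradicts Theorem \ref{local}.
\end{proof}

\section{The touchdown set for $N\ge N_p$}

Let $\cS_0(U)$ be the set of those $v\in\cS(U)$ which, on every open $U'\Subset U$, are uniform limits of positive elements of $\cS(U')$. This class is preserved by rescalings and by the limits in Lemma \ref{compact}. By Proposition \ref{branch}, $(\lambda^*)^{-1/(p+1)}(1-u^*)\in\cS_0(\Omega)$, and $\{u^*=1\}$ is a compact subset of $\Omega$. Theorem \ref{general}(2) is therefore a consequence of the next result.

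\begin{thm}\label{partial}
Assume $N\ge N_p$ and \eqref{cond}, and let $v\in\cS_0(U)$. Then $\{v=0\}$ has Hausdorff dimension at most $N-N_p$. If $N=N_p$, it has no accumulation point in $U$.
\end{thm}

\noindent The main step is to show that blow-up limits are homogeneous. We work on the cylinder $\cC=\R\times S^{N-1}$, with $x=e^t\theta$, and denote by $\ip\cdot\cdot$ the scalar product of $L^2(\cC)$. Set
\[
\kappa_0=\frac{N-2}2,\qquad\sigma=a+\frac{N-4}2>0,\qquad m=\sigma^2-\kappa_0^2-1=(a-1)(N+a-3)-1,
\]
so that \eqref{cond} means $m<2$. Introduce the operators
\[
\cK=\kappa_0^2-\Delta_\theta,\qquad\cD=-\partial_t^2+\cK+1-\sigma^2,
\]
\[
P=(\cD-2\sigma\partial_t)^2-4\cK,\qquad Q=(\cD+\sigma^2)^2-4\cK .
\]
We use the Fourier transform in $t$, with variable $\omega$, and spherical harmonics $Y_k$ of degree $k$. With $\kappa=k+\kappa_0\ge\frac32$, the symbols of $\cK$ and $\cD$ are $\kappa^2$ and
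\[
D=\omega^2+\kappa^2+1-\sigma^2\ge-m .
\]
We keep the letters $P,Q$ for the symbols of these operators. One has
\[
\Delta^2\big(r^{\alpha}Y_k\big)=\big[(\kappa^2+1-\xi^2)^2-4\kappa^2\big]r^{\alpha-4}Y_k,\qquad\xi=\alpha+\tfrac{N-4}2 .
\]
Take $\xi=\sigma+i\omega$ and $\xi=i\omega$ in this formula. If $v\in\cS(B_1)$ is positive, we find that $V(t,\theta)=e^{-at}v(e^t\theta)$ satisfies
\begin{equation}\label{cyl}
PV=-V^{-p}\ \text{ for }t<0,\qquad\int_\cC q\Phi^2\le\ip{Q\Phi}\Phi=:\|\Phi\|_Q^2\quad\forall\,\Phi\in C_c^\infty(\{t<0\}),
\end{equation}
where $q:=pV^{-p-1}$. The inequality is \eqref{stab} for $\phi=r^{(4-N)/2}\Phi$. Since
\[
Q=(\omega^2+(\kappa+1)^2)(\omega^2+(\kappa-1)^2)=|(1+i\omega)^2-\kappa^2|^2,
\]
the norm $\|\cdot\|_Q$ is equivalent to that of $H^2(\cC)$, and $\|\Phi\|_Q=\|\mathcal L\Phi\|_{L^2}$ with $\mathcal L=(\partial_t+1)^2-\cK$.

\medskip\noindent The dissipation term in the Pohozaev identity for \eqref{cyl} is the quadratic form of $\cD$, applied to $V_t$. It is indefinite when $m>0$, which for $p=2$ happens for all $N\ge5$. The following inequality will replace its positivity.

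\begin{lemma}\label{symbol}
Let $N\ge5$, $m<2$ and $b:=\sigma^2+4\omega^2$. There is $c>0$ such that, for all $\omega$ and $k$,
\[
{\rm Re}\,(Q-P)=\sigma^2(2D+b),\qquad|Q-P|^2\ge(1+c)\,\sigma^2b\,Q .
\]
\end{lemma}

\begin{proof}
Expanding, $Q-P=\sigma^2(2D+b)+4i\sigma\omega D$. Hence
\[
|Q-P|^2=\sigma^2b\big[(2D+\sigma^2)^2+4\sigma^2\omega^2\big]=\sigma^2b\,(Q+\Theta),\qquad\Theta:=3D^2+2\sigma^2D+4\sigma^2\omega^2+4\kappa^2 .
\]
As $Q\le(D+\sigma^2)^2$, it suffices to show that $\Theta\ge c(D+\sigma^2)^2$. If $D\ge0$, this follows from $\Theta\ge3D^2+4\kappa_0^2$. If $D<0$, then $m>0$ and $\sigma>1$. Substituting $\kappa^2=D+\sigma^2-1-\omega^2$ and using $D\ge-m$, we get
\[
\Theta=(D+2)(3D+2\sigma^2-2)+4(\sigma^2-1)\omega^2\ge(2-m)(2\kappa_0^2-m)>0,
\]
while $0<D+\sigma^2\le\sigma^2$.
\end{proof}

\begin{prop}\label{homog}
Assume $N\ge5$ and \eqref{cond}. Let $v\in\cS_0(U)$ with $v(x_0)=0$, and let $r_j\to0$. Then a subsequence of $r_j^{-a}v(x_0+r_j\,\cdot)$ converges locally uniformly to some $w\in\cS_0(\R^N)$ which is homogeneous of degree $a$.
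\end{prop}

\begin{proof}
Convergence follows from \eqref{zero} and Lemma \ref{compact}. We may assume that $x_0=0$, $\overline B_1\subset U$ and $v\le A|x|^a$ in $B_1$. It is enough to prove that, for some $t_0<0$,
\begin{equation}\label{goal}
\partial_t\big(e^{-at}v(e^t\theta)\big)\in L^2\big((-\infty,t_0)\times S^{N-1}\big).
\end{equation}
Indeed, rescalings act as translations in $t$, so \eqref{goal} forces $e^{-at}w(e^t\theta)$ to be independent of $t$.

Let $L\ge3$, to be fixed later, and let $T>L+2$. Let $\tilde v\in\cS(B_1)$ be a positive approximation of $v$, so close to $v$ that $V=e^{-at}\tilde v(e^t\theta)\le A+1$ for $-T-3\le t<0$. Choose $\chi(t)$ smooth, equal to $1$ on $[-T,-L-1]$, supported in $(-T-1,-L)$, and with $C^4$ norm bounded by an absolute constant. Put
\[
W=V_t,\qquad Z=\chi W,\qquad\cA=\big((-T-1,-T)\cup(-L-1,-L)\big)\times S^{N-1}.
\]
In what follows, $C$ depends only on $N$, $p$ and $A$. We first note that
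\begin{equation}\label{strip}
\|V\|_{H^2(\cA)}+\int_\cA V^{1-p}\le C .
\end{equation}
To see this, rescale $\tilde v$ by $e^{-T}$ or by $e^{-L}$. The rescaled function is bounded on $\{e^{-2}<|x|<e\}$, and by \eqref{morrey} its $(-p-1)$-th power has bounded integral there. This controls the second term. Interior elliptic estimates then bound the function in $W^{4,(p+1)/p}$ on $\{e^{-1}<|x|<1\}$. The Gagliardo--Nirenberg inequality, interpolating with $L^\infty$, bounds it in $W^{2,2(p+1)/p}\subset H^2$.

\medskip\noindent\emph{Step 1: the Pohozaev identity.} The equation in \eqref{cyl} reads
\[
\cD^2V-4\sigma\cD W+4\sigma^2V_{tt}-4\cK V+V^{-p}=0 .
\]
Multiplying by $\chi^2W$ and integrating by parts, we obtain
\[
4\sigma\ip{\cD W}{\chi^2W}=\ip{\cD V}{[\cD,\chi^2]W}-\int_\cC(\chi^2)'\Big\{\frac12(\cD V)^2+2\sigma^2W^2-2V\cK V-\frac{V^{1-p}}{p-1}\Big\}.
\]
The right-hand side is bounded, by \eqref{strip}. Since $\ip{\cD Z}Z=\ip{\cD W}{\chi^2W}+\int_\cC(\chi')^2W^2$, we conclude that
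\begin{equation}\label{poho}
|\ip{\cD Z}Z|\le C .
\end{equation}

\medskip\noindent\emph{Step 2: the linearized equation.} Differentiating \eqref{cyl} in $t$ gives $PW=qW$, so that
\[
qZ=PZ-h,\qquad h:=[P,\chi]W .
\]
The commutator $[P,\chi]$ has order three, and its coefficients vanish outside $\cA$. Moreover $\|W\|_{H^1(\cA)}\le C$. Moving two derivatives onto the test function, we get
\begin{equation}\label{err1}
|\ip h\Psi|\le C\|\Psi\|_Q\qquad\forall\,\Psi\in H^2(\cC).
\end{equation}
The operator $\mathcal B=\chi[P,\chi]$ has order three and real coefficients, so $\mathcal B+\mathcal B^*$ has order at most two. One integration by parts therefore gives
\begin{equation}\label{err2}
|\ip hZ|=\tfrac12|\ip{(\mathcal B+\mathcal B^*)W}W|\le C\|W\|^2_{H^1(\cA)}\le C .
\end{equation}

\medskip\noindent\emph{Step 3: stability.} Define
\[
\Psi_0:=-Q^{-1}(Q-P)Z,\qquad Y:=\|\Psi_0\|_Q .
\]
The function $\Psi_0$ is real, smooth, and belongs to $H^2(\cC)$. Write $\ip{bZ}Z=\int_\cC(\sigma^2Z^2+4Z_t^2)$. Plancherel's theorem, Lemma \ref{symbol} and \eqref{poho} give
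\begin{equation}\label{planch}
Y^2\ge(1+c)\sigma^2\ip{bZ}Z,\qquad\ip{(Q-P)Z}Z\le\sigma^2\ip{bZ}Z+C\le\frac{Y^2}{1+c}+C .
\end{equation}
Choose $\eta\in C_c^\infty((-\infty,0))$ with $0\le\eta\le1$, $\eta=1$ on $[-T-1,-L]$ and $|\eta'|+|\eta''|\le C/L$, and let $\Psi=\eta\Psi_0$. Since $\eta=1$ on the support of $Z$,
\begin{equation}\label{psi}
\ip{(Q-P)Z}\Psi=-Y^2,\qquad\|\Psi\|_Q\le\|\eta\mathcal L\Psi_0\|_{L^2}+\|[\mathcal L,\eta]\Psi_0\|_{L^2}\le\Big(1+\frac CL\Big)Y .
\end{equation}
We now apply the inequality in \eqref{cyl} to $Z+\Psi$ and discard the term $\int q\Psi^2\ge0$:
\[
\|Z+\Psi\|_Q^2\ge\ip{qZ}{Z+2\Psi}=\ip{PZ-h}{Z+2\Psi}.
\]
After rearranging and using \eqref{err1} and \eqref{err2}, this becomes
\[
\ip{(Q-P)Z}Z+2\ip{(Q-P)Z}\Psi+\|\Psi\|_Q^2\ge-C(1+Y).
\]
Inserting \eqref{planch} and \eqref{psi}, we obtain
\[
\Big(\frac c{1+c}-\frac CL\Big)Y^2\le C(1+Y).
\]
Fix $L$ large, depending only on $N$, $p$ and $A$. Then $Y\le C$, and \eqref{planch} yields
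\[
\int_{-T}^{-L-1}\!\!\int_{S^{N-1}}V_t^2\le\int_\cC Z^2\le C .
\]
Letting first $\tilde v\to v$ and then $T\to\infty$, we get \eqref{goal} by weak lower semicontinuity.
\end{proof}

\noindent It remains to carry out Federer's dimension reduction (see \cite[Chapter 11]{Gi}).

\begin{proof}[Proof of Theorem \ref{partial}]
Call the functions $w$ of Proposition \ref{homog} blow-ups of $v$ at $x_0$. We need three facts.

\medskip\noindent (i) \emph{If $v\in\cS_0(\R^N)$ is homogeneous and invariant under translations along a subspace $E$, then any blow-up $w$ at a zero $x_0\notin E$ is invariant along $E\oplus\R x_0$.} Invariance along $E$ is clear. For $v_j=r_j^{-a}v(x_0+r_j\,\cdot)$, homogeneity gives
\[
v_j(y+\tau x_0)=(1+\tau r_j)^av_j\big(y/(1+\tau r_j)\big),
\]
and we let $j\to\infty$.

\medskip\noindent (ii) \emph{Let $\beta>0$. At $\cH^\beta$-almost every zero of $v$ there is a blow-up $w$ with $\cH^\beta(\{w=0\})>0$.} Indeed, by the standard density theorem for the Hausdorff content $\cH^\beta_\infty$ \cite[Chapter 11]{Gi}, at $\cH^\beta$-almost every zero $x_0$ there are $r_j\to0$ such that $\cH^\beta_\infty(\{v_j=0\}\cap\overline B_1)$ stays bounded away from zero. By uniform convergence, any open cover of $\{w=0\}\cap\overline B_1$ also covers $\{v_j=0\}\cap\overline B_1$ for large $j$. Hence $\cH^\beta_\infty(\{w=0\})>0$.

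\medskip\noindent (iii) \emph{No $w\in\cS(\R^N)$ with $w(0)=0$ is invariant along a subspace of dimension $N-N_p+1$.} Otherwise $w(x',x'')=w_0(x')$ with $x'\in\R^{N_p-1}$. Testing \eqref{stab} on $\phi(x')\eta(x''/R)$, with $\eta$ a cut-off, and letting $R\to\infty$, we find $w_0\in\cS(\R^{N_p-1})$. This contradicts Theorem \ref{local}.

\medskip\noindent Suppose that $\cH^\beta(\{v=0\})>0$ for some $\beta>N-N_p$. By (ii) there is a homogeneous $w\in\cS_0(\R^N)$ with $\cH^\beta(\{w=0\})>0$. If $w$ is invariant along a subspace $E$ with $\dim E\le N-N_p$, then $\cH^\beta(E)=0$, and we can apply (ii) to $w$ at a zero outside $E$. By (i), we obtain a function with the same properties which is invariant along one more direction. Starting from $E=\{0\}$, we contradict (iii) after finitely many steps.

Finally, let $N=N_p$, and suppose that zeros $x_j\ne x_0$ of $v$ converge to $x_0\in U$. A blow-up at $x_0$ along $r_j=|x_j-x_0|$ is homogeneous and vanishes at a point of the unit sphere. By (i), a blow-up of it at that point is invariant along a line, which again contradicts (iii).
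\end{proof}

\begin{remark}\rm
Two questions remain open. First, for $p=2$ and $N\ge11$ we have $m>2$, and the inequality of Lemma \ref{symbol} fails at $\omega=0$, $k=0$. We expect that the bound $N-9$ on the dimension of $\{u^*=1\}$ still holds, but we have not proved it. Second, under (D) on a general domain, $\lambda^*$ is the end of the semi-stable branch issued from $0$. Lemma \ref{finite} excludes classical solutions for large $\lambda$, but we do not know whether they are excluded for every $\lambda>\lambda^*$.
\end{remark}

\end{document}
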